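\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,mathtools,geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\E{\mathbb{E}}
\newcommand\R{\mathbb{R}}
\newcommand\F{\mathbb{F}}
\newcommand\A{\mathbb{A}}
\newcommand\M{\mathcal{M}}
\newcommand\D{\mathcal{D}}
\newcommand\eps{\varepsilon}
\newcommand\leg[2]{\left(\frac{#1}{#2}\right)}

\begin{document}
\title[A power saving in the Chowla conjecture]{A power saving in the Chowla conjecture over every finite field of odd characteristic, with applications to the parity problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $q$ be a power of an odd prime $p$, and let $\mu$ be the M\"obius function of $\F_q[t]$. We show that for every $k$ there is $\delta=\delta(p,k)>0$ such that
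$$ \sum_{F \in I} \mu(a_1F+b_1)\cdots\mu(a_kF+b_k) \ll q^{(1-\delta)n} $$
for every interval $I$ of monic polynomials of degree $n$ and all pairwise non-proportional linear forms whose coefficients have degree at most $\delta n$. Sawin and Shusterman obtained a power saving in the Chowla conjecture when $q>p^2k^2e^2$. We need no lower bound on $q$, so that correlations of all orders over $\F_3$, for instance, are covered. We deduce that every pattern of parities occurs on almost prime $k$-tuples, that the Chowla conjecture holds along products of two primes, and that short sums of the Liouville function obey a Gaussian law.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the size of correlations of the M\"obius function over a fixed finite field. We begin with the basic case of fixed shifts, and then give the uniform statement that the applications require.

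\subsection{The M\"obius function and the Chowla conjecture}

Chowla \cite{chowla} conjectured that $\mu(n+h_1)\cdots\mu(n+h_k)$ has mean zero over the integers whenever $h_1,\dots,h_k$ are distinct. With logarithmic averaging, this was proved by Tao \cite{tao} for $k=2$ and by Tao and Ter\"av\"ainen \cite{tt} for odd $k$. For $k=2$, a power of the logarithm was saved by Pilatte \cite{pilatte} with logarithmic averaging, and recently in \cite{openai} with ordinary averaging.

Much of the interest of the conjecture comes from the parity problem in sieve theory. For that purpose mean zero is not enough. A sieve for $k$-tuples isolates a set of density about $(\log x)^{-k}$, and it calls for estimates in progressions whose moduli are as large as a power of $x$. One would therefore like a power saving that is uniform in the coefficients. This is far beyond the entropy decrement argument of \cite{tao,tt}.

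Now let $q$ be a power of a prime $p$, and let $\M_n$ be the set of monic polynomials of degree $n$ in $\F_q[t]$. Here the Chowla conjecture predicts that
\begin{equation}\label{conj}
\sum_{F \in \M_n} \mu(F+h_1)\cdots\mu(F+h_k) = o(q^n)
\end{equation}
as $n\to\infty$, for distinct $h_1,\dots,h_k\in\F_q[t]$. The variant in which $n$ is fixed and $q\to\infty$ is due to Carmon and Rudnick \cite{cr} for odd $q$ and to Carmon \cite{carmon} for even $q$. For fixed $q$, Sawin and Shusterman \cite{ss} proved \eqref{conj}, with a power saving, when $p$ is odd and
\begin{equation}\label{ss-cond}
q>p^2k^2e^2;
\end{equation}
see \cite{ss2} for non-linear polynomials. Condition \eqref{ss-cond} excludes every prime field, and over any given field it allows only finitely many $k$. For arbitrary $q$, Klurman, Mangerel and Ter\"av\"ainen \cite{kmt} proved the logarithmically averaged form of \eqref{conj} for $k=2$, by adapting the argument of \cite{tao}.

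We remove \eqref{ss-cond} and keep the power saving.

\begin{theorem}[Chowla conjecture with a power saving]\label{chow}
Let $p$ be an odd prime and let $k\geq1$. There is $\delta=\delta(p,k)>0$ such that for every power $q$ of $p$ and all distinct $h_1,\dots,h_k\in\F_q[t]$ of degree at most $\delta n$, one has
$$ \sum_{F \in \M_n} \mu(F+h_1)\cdots\mu(F+h_k) \ll_{q,k} q^{(1-\delta)n}. $$
\end{theorem}

\subsection{More general linear forms}

An \emph{interval} in $\M_n$ is a set $\{F:\deg(F-F_0)<\ell\}$ with $F_0\in\M_n$ and $0\leq\ell\leq n$. Let $\lambda$ denote the Liouville function. We extend $\mu$ and $\lambda$ to all non-zero polynomials by ignoring the leading coefficient. Our main theorem is as follows.

\begin{theorem}[Linear forms in intervals]\label{main}
Let $p$ be an odd prime and let $k\geq1$. There is $\delta=\delta(p,k)>0$ with the following property. Let $q$ be a power of $p$, and let $a_i,b_i\in\F_q[t]$, $1\leq i\leq k$, have degree at most $\delta n$. Suppose that $a_i\neq0$ for all $i$ and $a_ib_j\neq a_jb_i$ for $i\neq j$. Then for every interval $I\subset\M_n$,
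$$ \sum_{F \in I} \mu(a_1F+b_1)\cdots\mu(a_kF+b_k) \ll_{q,k} q^{(1-\delta)n}. $$
The same holds with $\lambda$ in place of $\mu$.
\end{theorem}

\begin{remark}
Substituting $F=MF_1+c$, one obtains cancellation in every residue class to every modulus $M$ of degree at most $\delta n/2$ in Theorem \ref{chow}, when the shifts are fixed. Thus correlations of every order have a positive level of distribution.
\end{remark}

\begin{remark}
Our $\delta$ is effective but very small. For large $q$, the results of \cite{ss} save much more and allow much larger coefficients. In particular, our range of coefficients is too short to count prime tuples. The proof depends on the odd characteristic, and it says nothing about the integers or about general multiplicative functions.
\end{remark}

We give three consequences, which are proved in Section \ref{applications}. Each uses the strength of the error term. In all of them $q$ is any fixed odd prime power. Call a tuple of distinct polynomials \emph{admissible} if it misses a residue class modulo every prime.

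\begin{corollary}[Parity on almost prime tuples]\label{parity}
Let $h_1,\dots,h_k$ be admissible and let $\eps>0$. There is $\kappa=\kappa(q,k,\eps)>0$ such that the following holds for all large $n$. Among the $F\in\M_n$ for which $\prod_i(F+h_i)$ has no prime factor of degree at most $\kappa n$, each of the $2^k$ values of $(\lambda(F+h_1),\dots,\lambda(F+h_k))$ occurs with frequency within $\eps$ of $2^{-k}$.

In particular, there are $\gg q^n/n^k$ polynomials $F\in\M_n$ for which each $F+h_i$ has $O_{q,k}(1)$ prime factors, and these $k$ numbers of prime factors have any prescribed parities.
\end{corollary}

\begin{corollary}[Chowla conjecture along products of two primes]\label{semiprime}
Let $h_1,\dots,h_k$ be distinct and non-zero, and let $\mathcal{S}_n$ be the set of $F\in\M_n$ that are products of exactly two primes. Then, as $n\to\infty$,
$$ \frac{1}{|\mathcal{S}_n|}\sum_{F\in\mathcal{S}_n}\mu(F+h_1)\cdots\mu(F+h_k)\ll\frac{\log\log n}{\log n}. $$
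\end{corollary}

The last consequence is a function field form of a prediction of Good and Churchhouse \cite{gc}.

\begin{corollary}[Gaussian law]\label{gauss}
Let $\ell=\ell(n)$ tend to infinity with $\ell=o(n)$, and draw $F$ uniformly from $\M_n$. Then $q^{-\ell/2}\sum_{\deg h<\ell}\lambda(F+h)$ converges in distribution to a standard Gaussian.
\end{corollary}

\subsection{Proof ideas}

We describe the argument for Theorem \ref{chow}. It starts from an observation of Sawin and Shusterman \cite{ss}, closely related to work of Conrad, Conrad and Gross \cite{ccg}. On a \emph{line} $z\mapsto X+Yz^p$, the M\"obius function is essentially a shifted quadratic character, whose modulus is the Wronskian $W(X,Y)=X'Y-XY'$. A correlation therefore restricts on each line to a character sum, which is much shorter than its modulus. In \cite{ss} such sums are bounded by \'etale cohomology, and this is the source of \eqref{ss-cond}.

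When the modulus has only small prime factors, one can instead use the differencing method of Heath-Brown \cite{hb} and Graham and Ringrose \cite{gr}, which works for every $q$. Our plan is to cover $\M_n$ evenly by lines on which all $k$ Wronskians are nearly smooth. This seems to trade one $k$-point problem for another, but we can choose the lines so that the new problem has finite complexity. There are three steps.

The first is to write
$$ F=\frac{f+w\xi^p}{d}, $$
where $f$, $\xi$ and the prime $d$ have small degree and $w$ has degree close to $n$ (Section \ref{line-sec}). Varying $\xi$ in a residue class modulo $d$ produces a line. Up to a power of $d$, its Wronskians are $W(f+h_id,w)$. These are linear maps of the long variable $w$ with different kernels, so they can be separated by the Cauchy--Schwarz inequality. The kernels move with $d$, and a concatenation argument then gives control by a single Gowers norm. The dilation of the shifts by a prime is borrowed from \cite{tao,tt}, where the resulting divisibility condition has to be removed by the entropy decrement argument. Here the condition $d\mid f+w\xi^p$ costs nothing. It only fixes $\xi$ modulo $d$, and the Wronskians do not involve $\xi$.

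The second step is to construct a Gowers uniform weight on the nearly smooth values of a Wronskian (Section \ref{weight-sec}). These values lie in a hyperplane of $\F_q(t)$ over $\F_q(t^p)$, a set of density about $q^{-n/p}$. We insert small prime factors a few at a time, which leaves a cofactor of degree a little over $n/p$. That cofactor lies in a second hyperplane, which depends on the inserted primes. There are so many choices of these primes that a basis of the second hyperplane behaves like a tuple of free variables. This lets us factor the cofactor too.

A last cofactor remains, whose degree is a small multiple of $n$ but is still too large for differencing. The third step (Section \ref{main-sec}) is to condition on the character attached to it. This fixes only a fraction of the coefficients of $w$, so the small primes are still random. A second concatenation then removes them from the problem, and Weil's bound finishes the proof.

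\section{Notation}\label{notation-sec}

Fix $p$, $q$ and $k$. We write $\A=\F_q[t]$, $K=\F_q(t)$, $R=\F_q[t^p]$ and $K^p=\F_q(t^p)$. Let $\A_N$ be the group of polynomials of degree less than $N$, and let $R_J\coloneqq\{z^p:z\in\A_J\}$. Dimensions are over $\F_q$, and $|X|=q^{\deg X}$. A \emph{prime}, usually denoted $\pi$, is a monic irreducible polynomial. Frobenius is bijective modulo a squarefree polynomial $Q$, so
\begin{equation}\label{frob}
R_J\to\A/Q\A \text{ is surjective if $Q$ is squarefree and } \deg Q\leq J.
\end{equation}
For $g\neq0$ the map $w\mapsto W(g,w)=g'w-gw'$ is $K^p$-linear on $K$, with kernel $gK^p$.

Let $\Lambda\subset\A$ be an $R$-module. For each class modulo $p$ that contains the degree of a non-zero element of $\Lambda$, choose such an element $v_l$ of least degree. Cancelling leading terms shows that the $v_l$ generate $\Lambda$, and $\deg\sum_l r_lv_l=\max_l\deg(r_lv_l)$ for $r_l\in R$. We call $(v_l)$ a \emph{reduced basis}. A \emph{box} is a group of the form $\Lambda\cap\A_N$. It decomposes as
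\begin{equation}\label{box}
\Lambda\cap\A_N=\bigoplus_l R_{J_l}v_l,\qquad J_l\coloneqq\#\{j\geq0:pj+\deg v_l<N\}.
\end{equation}

We use the parameters
$$ \gamma\coloneqq\frac1{10kp},\qquad m\coloneqq\lfloor\eta n\rfloor, $$
where $\eta>0$ is sufficiently small in terms of $p$ and $k$. We take $\delta$ small in terms of $p,k,\eta$, and we may assume that $n$ is large in terms of all of these and $q$. \emph{The constant implied by $O(m)$ never depends on $\eta$ or $q$.} Other implied constants, including the exponent in $n^{O(1)}$, may depend on $q,k,\eta$. A non-zero polynomial of degree $O(n)$ has $q^{o(n)}$ monic divisors and $O(1)$ prime factors of degree $m$. We write $\E$ both for averages over finite sets and for expectations.

We shall use the following classical facts; see \cite{rosen}, \cite{ccg} and \cite[Chapter 11]{ik}. Jacobi symbols ignore the leading coefficient of the denominator.
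\begin{itemize}
\item (Primes in progressions) For $a\neq0$, the number of primes of degree $m$ congruent to $1$ modulo $a$ is $q^m/(m\phi(a))+O(q^{m/2}(1+\deg a))$.
\item (Pellet's formula and reciprocity) For non-zero $X,Y$ one has $\mu(X)=\pm\leg{X'}{X}$ and $\leg XY=\pm\leg YX$. The signs depend only on the degrees and leading coefficients of $X$ and $Y$.
\item (Weil's bound) If a polynomial $P$ over $\A/\pi\A$ has a simple root, then the mean of $\leg{P(w)}{\pi}$ over $w\in\A/\pi\A$ is at most $(\deg P)|\pi|^{-1/2}$ in absolute value.
\end{itemize}

\section{Box norms and concatenation}\label{box-sec}

The material in this section is known, and we include proofs of the forms that we need. Let $V$ be a finite abelian group with subgroups $H_1,\dots,H_r$. For $f:V\to\R$, define
$$ \|f\|_{H_1,\dots,H_r}^{2^r}\coloneqq\E_{x\in V}\,\E_{h_1\in H_1,\dots,h_r\in H_r}\prod_{\omega\in\{0,1\}^r}f(x+\omega\cdot h). $$
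When every $H_j$ is $V$, this is the Gowers norm $\|f\|_{U^r(V)}$. We recall some standard properties (see \cite[Appendix B]{gt}, \cite{kuca}). The average above is non-negative, even if $x$ is confined to a coset of a subgroup containing every $H_j$. The norm does not increase when a subgroup is enlarged, and does not decrease when a subgroup is appended to the list. With $\Delta_hf(x)\coloneqq f(x)f(x+h)$, one has
\begin{equation}\label{recur}
\|f\|_{H_1,\dots,H_r}^{2^r}=\E_{h\in H_1}\|\Delta_hf\|_{H_2,\dots,H_r}^{2^{r-1}}.
\end{equation}
If each $b_j(x,h)$ is $1$-bounded and independent of $h_j$, then $r$ applications of Cauchy--Schwarz give
\begin{equation}\label{cs}
\Big|\E_{x,h}f(x+h_1+\dots+h_r)\prod_jb_j(x,h)\Big|\leq\|f\|_{H_1,\dots,H_r}.
\end{equation}
In particular, if each $b_j:V\to[-1,1]$ is $H_j$-invariant, then
\begin{equation}\label{gvn}
|\E_{x\in V}f(x)b_1(x)\cdots b_r(x)|\leq\|f\|_{H_1,\dots,H_r}.
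\end{equation}

\begin{lemma}[Pulling back]\label{pull}
Let $s\geq2$ and let $T:V'\to V$ be an affine map. Let $H_1,\dots,H_s$ be subgroups of $V'$ whose images under the linear part of $T$ have index at most $B$ in $V$. Then $\|f\circ T\|_{H_1,\dots,H_s}\leq B\|f\|_{U^s(V)}$.
\end{lemma}

\begin{proof}
Let $H_j'$ be the images. Then $\|f\circ T\|^{2^s}_{H_1,\dots,H_s}$ is the average defining $\|f\|_{H_1',\dots,H_s'}^{2^s}$, with $x$ confined to the coset $T(V')$. By non-negativity, freeing $x$ costs a factor of at most $B$. By \eqref{recur} and non-negativity, so does replacing any one $H_j'$ by $V$. Finally $s+1\leq2^s$.
\end{proof}

A \emph{dual function} of order $s$ on $V$ is a function
$$ \D(x)=\E_{h\in V^s}\prod_{\omega\in\{0,1\}^s\setminus\{0\}}f_\omega(x+\omega\cdot h),\qquad f_\omega:V\to[-1,1]. $$

\begin{lemma}[Dual functions]\label{dual}
Let $s\geq2$.
\begin{itemize}
\item[(i)] If $V'$ is a subgroup of $V$ and $b:V'\to\R$, then $|\E_{V'}b\D|\leq\|b\|_{U^s(V')}$ for every dual function $\D$ of order $s$ on $V$.
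\item[(ii)] If $b:V\to[-B,B]$ and $|\E_Vb\D|\leq\eps$ for all such $\D$, then $\|b\|_{U^s(V)}^{2^s}\leq B^{2^s-1}\eps$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), replace $h$ by $h+h'$ with $h'\in(V')^s$, fix $h$, and apply the Gowers--Cauchy--Schwarz inequality on $V'$. For (ii), take every $f_\omega$ to be $b/B$.
\end{proof}

Concatenation theorems originate with Tao and Ziegler \cite{tz}, and quantitative ones with Peluse and Prendiville \cite{pp}. The next lemma and its proof are essentially due to Kuca \cite[\S2]{kuca}; see also \cite{kkl}.

\begin{lemma}[Concatenation]\label{concat}
For all $r,\ell\geq1$ there are $s\geq2$ and $c>0$ with the following property. Let $H_1,\dots,H_r$ be subgroups of $V$ depending on a random parameter $\theta$. Suppose that for each $j$, with probability at least $1-\eps$, the sum of $\ell$ independent copies of $H_j$ has index at most $B$. Then for every $f:V\to[-1,1]$,
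$$ \E_\theta\|f\|_{H_1,\dots,H_r}\ll_{r,\ell}\big(\eps+B\|f\|_{U^s(V)}\big)^c. $$
\end{lemma}

\begin{proof}
Let $\theta'$ be an independent copy of $\theta$, with subgroups $H_j'$. We first claim that
\begin{equation}\label{onestep}
\Big(\E_\theta\|f\|^{2^r}_{H_1,\dots,H_r}\Big)^{2^{2r-1}}\leq\E_{\theta,\theta'}\|f\|^{2^{2r-1}}_{H_1+H_1',H_2,\dots,H_r,H_2',\dots,H_r'}.
\end{equation}
By Cauchy--Schwarz in $x$, the square of $\E_\theta\|f\|^{2^r}_{H_1,\dots,H_r}$ is at most
$$ \E_{\theta,\theta'}\E_{x,h,h'}\prod_{\omega\neq0}f(x+\omega\cdot h)f(x+\omega\cdot h'). $$
Fix $h_1,h_1'$ and replace $x$ by $x-\sum_{j\geq2}(h_j+h_j')$. Every factor with $\omega\neq(1,0,\dots,0)$ is now independent of one of the variables $h_j,h_j'$ with $j\geq2$. By \eqref{cs}, the inner average is at most the norm of $f(\cdot+h_1)f(\cdot+h_1')$ along $H_2,\dots,H_r,H_2',\dots,H_r'$. H\"older's inequality and \eqref{recur} give \eqref{onestep}. (For $r=1$, the first application of Cauchy--Schwarz already does so.)

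Now consider a list of subgroups depending on independent copies $\theta_1,\theta_2,\dots$ of $\theta$. Suppose that each entry is either \emph{simple}, meaning equal to some $H_j(\theta_a)$, or \emph{doubled}, meaning that it contains some $H_j(\theta_a)+H_j(\theta_b)$ with $a\neq b$. Choose $a$ for which there is a simple entry. Fix the other parameters, and use \eqref{recur} to difference $f$ along the entries that do not involve $\theta_a$. Apply \eqref{onestep} to the remaining entries, with a simple one listed first, and average using H\"older's inequality.

The result is a list of the same kind, whose averaged norm is at least a bounded power of the previous one. The parameter $\theta_a$ has been replaced by two parameters, each with one simple entry fewer. Thus $\sum_a3^{n_a}$ decreases, where $n_a$ counts the simple entries belonging to $\theta_a$. After $O_r(1)$ steps every entry is doubled.

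Repeat the whole procedure $\lceil\log_2\ell\rceil$ times, each time treating the current tuple of parameters as a single parameter. Every entry then contains a sum of $\ell$ independent copies of some $H_j$. Append $V$ to the list and let $s$ be its length. With probability at least $1-s\eps$ every entry has index at most $B$, and Lemma \ref{pull} applies.
\end{proof}

\section{Uniform weights on nearly smooth polynomials}\label{weight-sec}

\begin{definition}
A non-zero polynomial is \emph{regular} if it is a product of primes of degree exactly $m$ and a polynomial of degree at most $\gamma n$.
\end{definition}

In this section we construct signed weights that are supported on regular polynomials and are close to $1$ in a Gowers norm. It is essential that the saving $q^{-cn}$ has $c$ independent of $\eta$, since this will let us absorb losses of size $q^{O(m)}$. In each statement $\eta$ is assumed small in terms of the parameters on which $c$ depends. For a box $V$ and a monic $y$, we write
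$$ V_y\coloneqq\{x\in\A:xy\in V\}, $$
which is again a box.

\begin{lemma}[Inserting prime factors]\label{force}
Let $s\geq2$ and $0<\kappa<1$. There is $c=c(p,s,\kappa)>0$ such that the following holds for every box $V\subset\A_{2n}$ with $\dim V\geq\kappa n$. There are real numbers $\alpha(y)$, supported on squarefree products $y$ of primes of degree $m$, such that
\begin{itemize}
\item[(i)] $\dim V_y=\dim V-\deg y\in[\kappa n/2,\kappa n]$ whenever $\alpha(y)\neq0$;
\item[(ii)] $\sum_y|\alpha(y)|\ll1$ and $|\alpha(y)|\leq n^{O(1)}/|y|$;
\item[(iii)] for every dual function $\D$ of order $s$ on $V$,
$$ \E_V\D=\sum_y\alpha(y)\,\E_{x\in V_y}\D(xy)+O(q^{-cn}). $$
\end{itemize}
\end{lemma}

\begin{proof}
Put $L\coloneqq\lfloor\kappa n/(2^spm)\rfloor$, so that $L=O(1)$ and $\kappa n/(2^{s+1}p)\leq Lm\leq\kappa n/(2^sp)$. We show how to expand a term $\E_{x\in V_y}\D(xy)$ with $\dim V_y>\kappa n$.

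By \eqref{box}, $V_y$ contains $R_Jv$ for some $v\neq0$ and $J\geq\kappa n/p\geq2^sLm$. Choose disjoint sets $\mathcal P_1,\dots,\mathcal P_L$ of primes of degree $m$ not dividing $vy$, each of size at least $q^m/(4Lm)$. By \eqref{frob}, $V_y$ is equidistributed modulo any product of at most $2^sL$ distinct primes from these sets. Let $\nu_l(x)\coloneqq\E_{\pi\in\mathcal P_l}\,q^m1_{\pi\mid x}$, and write
\begin{equation}\label{identity}
1=\prod_{l=1}^L(1-\nu_l)+\sum_{\emptyset\neq S\subset\{1,\dots,L\}}(-1)^{|S|+1}\prod_{l\in S}\nu_l.
\end{equation}
(A similar product of centred divisibility conditions is used in \cite{pilatte}.) By the Chinese remainder theorem, the $2^s$-th power of the $U^s(V_y)$ norm of the first term is
\begin{equation}\label{cube}
\prod_{l=1}^L\ \E_{(\pi_\omega)\in\mathcal P_l^{\{0,1\}^s}}\ \E_{x\in V_y,\,h\in V_y^s}\prod_{\omega}\big(1-q^m1_{\pi_\omega\mid x+\omega\cdot h}\big).
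\end{equation}
Partition the vertices $\omega$ according to the value of $\pi_\omega$. The inner average factors over the blocks, and a block with one vertex contributes zero. A block with $j\geq2$ vertices contributes $O(q^{m(j-2)})$, because any two vertices of the cube are independent. The probability that $j$ given primes coincide is $|\mathcal P_l|^{1-j}$. Each factor of \eqref{cube} is therefore at most $n^{O(1)}q^{-m}\leq q^{-m/2}$ in absolute value, and \eqref{cube} is at most $q^{-Lm/2}$.

Multiply \eqref{identity} by $\D(xy)$, average over $V_y$, and apply Lemma \ref{dual}(i) to the subgroup $yV_y$ of $V$. With $y'\coloneqq y\prod_{l\in S}\pi_l$, we obtain
$$ \E_{x\in V_y}\D(xy)=\sum_{S\neq\emptyset}(-1)^{|S|+1}\,\E_{\pi_l\in\mathcal P_l\ (l\in S)}\,\E_{x\in V_{y'}}\D(xy')+O\big(q^{-Lm/2^{s+1}}\big). $$
Here $y'$ is squarefree if $y$ is, and $\dim V_{y'}=\dim V_y-m|S|$.

Start from $y=1$, and expand until every term has $\dim V_y\leq\kappa n$. The choices made do not depend on $\D$. Each step lowers the dimension by at least $m$ and at most $\kappa n/2$, so there are $O(1)$ rounds and (i) holds. Each round multiplies the total absolute weight by at most $2^L$, which gives (iii) and the first part of (ii). A given $y$ arises in $O(1)$ ways, each of weight at most $\prod_{\pi\mid y}4Lmq^{-m}$, which gives the rest of (ii).
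\end{proof}

\begin{corollary}\label{beta}
Let $s\geq2$. There is $c=c(p,k,s)>0$ such that for $\gamma n\leq M\leq2n$ there is a function $\beta_M:\A_M\to\R$, supported on regular polynomials, with $|\beta_M|\leq n^{O(1)}$ and $\|\beta_M-1\|_{U^s(\A_M)}\ll q^{-cn}$.
\end{corollary}

\begin{proof}
Apply Lemma \ref{force} with $V=\A_M$ and $\kappa=\gamma$. Put $\beta_M(X)\coloneqq\sum_{y\mid X}\alpha(y)|y|$ for $X\neq0$, and $\beta_M(0)\coloneqq0$. Since $V_y=\A_{M-\deg y}$, part (i) gives the support condition, and (ii) gives the pointwise bound. The terms with $x=0$ contribute $O(q^{-\gamma n/2})$ to (iii). Hence $\E(\beta_M-1)\D$ has a power saving for every dual function $\D$, and Lemma \ref{dual}(ii) applies.
\end{proof}

In a hyperplane, Lemma \ref{force} leaves a cofactor of degree about $n/p$, which is too large. The next proposition overcomes this. Put $N_1\coloneqq n+3m$.

\begin{proposition}[Regular polynomials in a hyperplane]\label{sigma}
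Let $s\geq2$. There is $c=c(p,k,s)>0$ with the following property. Let $\Lambda\subset\A$ be an $R$-module of rank $p-1$ generated by polynomials of degree at most $6pm$, and let $V=\Lambda\cap\A_{N_1}$. Then there is $\sigma:V\to\R$, supported on regular polynomials, with
$$ |\sigma|\leq n^{O(1)},\qquad\|\sigma-1\|_{U^s(V)}\ll q^{-cn}. $$
\end{proposition}

\begin{proof}
Take $\beta_M$ from Corollary \ref{beta} with $2^s-1$ in place of $s$, and let $c_1$ be the exponent there. We may assume $c_1<1/p$. Put $\kappa\coloneqq c_1/(4p)$.

A reduced basis of $\Lambda$ has degrees at most $6pm$, so $\dim V=(1-1/p)N_1+O(m)$. Apply Lemma \ref{force} to $V$. For $y$ in the support of $\alpha$, write
$$ D\coloneqq\deg y,\qquad M\coloneqq N_1-D,\qquad e\coloneqq\dim V_y=\dim V-D. $$
Then $V_y\subset\A_M$, $\kappa n/2\leq e\leq\kappa n$ and $M=n/p+e+O(m)$. Define
$$ \sigma(X)\coloneqq\sum_{y\mid X}\alpha(y)|y|\,\beta_{N_1-\deg y}(X/y). $$
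This has the required support and size. For a dual function $\D$ of order $s$ on $V$, Lemmas \ref{force}(iii) and \ref{dual}(i) give
$$ |\E_V(\sigma-1)\D|\ll q^{-cn}+\sum_y|\alpha(y)|\,\|\beta_M-1\|_{U^s(V_y)}. $$
Fix $D$, and hence $M$ and $e$, and put $b\coloneqq(\beta_M-1)/(1+\|\beta_M\|_\infty)$. By Lemma \ref{dual}(ii), Lemma \ref{force}(ii) and H\"older's inequality, it suffices to show that
\begin{equation}\label{goal}
q^{-D}\sum_y\|b\|_{U^s(V_y)}^{2^s}\ll q^{-cn}
\end{equation}
for some $c=c(p,k,s)>0$, where $y$ runs over the elements of degree $D$ in the support of $\alpha$.

\emph{Step 1: the shape of $V_y$.} The module $\Lambda_y\coloneqq\{x\in\A:xy\in\Lambda\}$ contains $y^{p-1}\Lambda$ and has rank $p-1$. Choose a reduced basis $v_1,\dots,v_{p-1}$, so that $V_y=\bigoplus_lR_{J_l}v_l$ with $\sum_lJ_l=e$. Put
$$ J\coloneqq\left\lceil\frac{(p+1)e}{p(p-1)}\right\rceil. $$
If some $J_l$ exceeds $J$, then $\deg v_l<M-pJ$, so $y$ divides a non-zero element of $\Lambda\cap\A_{N_1-pJ}$. This box has dimension $\dim V-(p-1)J\leq D-e/p$. By the divisor bound, such $y$ contribute at most $q^{-e/p+o(n)}$ to \eqref{goal}. For the remaining $y$ and every $l$, we have
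$$ J_l\geq e-(p-2)J\geq e/p^2. $$
At the cost of a factor $n^{O(1)}$, we fix the numbers $J_l$.

\emph{Step 2: freeing the basis.} The tuple $v=(v_1,\dots,v_{p-1})$ lies in the group
$$ \mathcal V\coloneqq\prod_l\A_{M-p(J_l-1)}, $$
whose dimension is
$$ (p-1)(N_1-D)-p(\dim V-D)+p(p-1)=D+O(m). $$
We claim that $v$ determines $y$. Let $U$ be the $K^p$-span of $\Lambda$, so that $v$ spans $y^{-1}U$. The set $\{z\in K:zU\subset U\}$ is a field containing $K^p$. It is not $K$, and $[K:K^p]=p$ is prime, so it is $K^p$. Thus $v$ determines $y$ up to a $p$-th power in $K$. As $y$ is monic and squarefree, the claim follows.

Let $\mathcal R\coloneqq\prod_lR_{J_l}$. For any $v\in\mathcal V$, let $\Gamma(v)\geq0$ be the $2^s$-th power of the $U^s(\mathcal R)$ norm of $r\mapsto b(r\cdot v)$. When $v$ is the basis attached to $y$, this equals $\|b\|^{2^s}_{U^s(V_y)}$. By non-negativity, the terms of \eqref{goal} under consideration contribute at most
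$$ q^{O(m)}\E_{v\in\mathcal V}\Gamma(v)=q^{O(m)}\,\E_{(r_\omega)}\E_{v\in\mathcal V}\prod_{\omega\in\{0,1\}^s}b(r_\omega\cdot v), $$
where $(r_\omega)$ is a uniformly random $s$-dimensional cube in $\mathcal R$.

\emph{Step 3: Cauchy--Schwarz.} For $\omega\neq0$, the vertices $r_0$ and $r_\omega$ are independent. So the minor $r_{0,1}r_{\omega,2}-r_{0,2}r_{\omega,1}$ vanishes with probability at most $2q^{-e/p^2}$. Suppose that none of these minors vanishes. The factor $b(r_\omega\cdot v)$ is invariant under
$$ H_\omega\coloneqq\{(r_{\omega,2}z,-r_{\omega,1}z,0,\dots,0):z\in\A_{M-2pe}\}\subset\mathcal V. $$
The map $v\mapsto r_0\cdot v$ is injective on $H_\omega$, so it sends $H_\omega$ to a subgroup of index $q^{2pe}$ in $\A_M$. By \eqref{gvn} and Lemma \ref{pull}, the average over $v$ is at most
$$ q^{2pe}\|b\|_{U^{2^s-1}(\A_M)}\ll q^{-c_1n/2}. $$

In total, the left side of \eqref{goal} is at most $q^{O(m)}(q^{-\kappa n/(2p^2)}+q^{-c_1n/2})$. This proves \eqref{goal} when $\eta$ is small enough.
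\end{proof}

\section{A random line and its Wronskians}\label{line-sec}

Let $a_i,b_i$ be as in Theorem \ref{main}, and put $a\coloneqq a_1\cdots a_k$. We take $\delta$ so small that $k\delta n\leq m/(4p)$. Put $N\coloneqq n+m-5pm$. Choose the following in turn, each uniformly at random:
\begin{itemize}
\item a prime $d$ of degree $m$ with $d\equiv1\pmod a$;
\item $\xi\in\M_{5m}$ coprime to $d$;
\item $f\in\A_{(5p+1)m}$;
\item $w\in\M_N$ such that $d\mid f+w\xi^p$.
\end{itemize}
There are at least $q^m/(2m|a|)$ choices for $d$. Define
$$ F\coloneqq\frac{f+w\xi^p}{d}\in\M_n,\qquad g_i\coloneqq a_if+b_id,\qquad W_i\coloneqq W(g_i,a_iw)\in\A_{N_1}. $$
For fixed $d$ and $\xi$, the map $(f,w)\mapsto F$ is onto $\M_n$, by division with remainder. Its fibres are the sets
\begin{equation}\label{fibre}
\{(f-u\xi^p,w+u):u\in\A_m\}.
\end{equation}
Hence $F$ is uniformly distributed in $\M_n$.

Let $s=s(p,k)$ be the order given by Lemma \ref{concat} for $r=2k-1$ and $\ell=p$. For each $i$ and each possible value $g\neq0$ of $g_i$, the module $W(g,a_i\A)$ has rank $p-1$. It is generated by the $W(g,a_it^l)$ with $0\leq l<p$, which have degree at most $6pm$. Let $\sigma_{i,g}$ be the weight that Proposition \ref{sigma} assigns to this module, and put $\sigma_{i,0}\coloneqq0$. Define
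$$ \rho=\rho(d,f,w)\coloneqq\prod_{i=1}^k\sigma_{i,g_i}(W_i). $$
Then $|\rho|\leq n^{O(1)}$, and $\rho$ vanishes unless all the $W_i$ are regular. Note that $\rho$ does not involve $\xi$.

\begin{proposition}[Even covering]\label{cover}
There is $c=c(p,k)>0$ such that
$$ \E\,\big|\E(\rho\mid d,\xi,F)-1\big|^2\ll q^{-cm}. $$
\end{proposition}

\begin{proof}
Let $u\in\A_m$ be uniform and independent of the other variables, and put $\tilde\rho\coloneqq\rho(d,f-u\xi^p,w+u)$. By \eqref{fibre}, the left side is $\E\rho\tilde\rho-2\E\rho+1$. The product $\rho\tilde\rho$ has the $2k$ factors
\begin{equation}\label{factors}
\sigma_{j,g_j}\big(W(g_j,a_jw)\big),\qquad\sigma_{j,\tilde g_j}\big(W(\tilde g_j,a_j(w+u))\big)\qquad(1\leq j\leq k),
\end{equation}
where $\tilde g_j\coloneqq g_j-a_ju\xi^p$. By telescoping, it suffices to bound each expectation
\begin{equation}\label{tele}
\E\big(\sigma_{i,g_i}(W_i)-1\big)\Pi,
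\end{equation}
where $\Pi$ is a product of some of the other $2k-1$ factors. Here we may take the distinguished factor from $\rho$, because $(f,w,u)\mapsto(f-u\xi^p,w+u,-u)$ preserves the distribution and exchanges $\rho$ with $\tilde\rho$.

We have $g_i=a_i\big(f+b_i(d-1)/a_i\big)+b_i$, and $b_i(d-1)/a_i\in\A_{(5p+1)m}$. So $g_i$ is independent of $\theta\coloneqq(d,\xi,u)$. Condition on its value $g$; the case $g=0$ has probability at most $q^{-m}$ and may be discarded. The function
$$ b(w)\coloneqq\sigma_{i,g}(W(g,a_iw))-1 $$
on $\M_N$ does not depend on $\theta$. We identify $\M_N$ with $\A_N$ by translation. The kernel of $w\mapsto W(g,a_iw)$ has rank one over $R$, so the image of $\A_N$ has dimension at least $N-\lceil N/p\rceil$. It therefore has index $q^{O(m)}$ in the domain of $\sigma_{i,g}$. By Lemma \ref{pull} and Proposition \ref{sigma},
\begin{equation}\label{bsmall}
\|b\|_{U^s(\A_N)}\ll q^{O(m)-c_2n},\qquad c_2=c_2(p,k)>0.
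\end{equation}

Given $g$ and $\theta$, the polynomial $f$ is determined, and $w$ is uniform on a coset of $d\A_{N-m}$. Each of the other factors in \eqref{factors} is invariant under translation of $w$ by the group
\begin{equation}\label{Hdef}
H=\big(d^pa_j^{p-1}g^*R\big)\cap\A_N\subset d\A_{N-m},
\end{equation}
where $g^*$ is $g_j$ or $\tilde g_j$ as appropriate. Call these groups $H_1,\dots,H_{2k-1}$. By \eqref{gvn}, the average over $w$ in \eqref{tele} is at most $n^{O(1)}$ times the norm of $b$ along these groups, taken on that coset.

Now $b$ is invariant under $a_i^{p-1}gR_m\subset\A_N$. If $d\nmid g$, then by \eqref{frob} this group permutes the cosets of $d\A_{N-m}$ transitively. In that case the norm on each coset equals the norm on all of $\M_N$. The event $d\mid g$ has probability $O(q^{-m/2})$. Hence, given $g$, the expression \eqref{tele} is bounded by
\begin{equation}\label{tele2}
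n^{O(1)}\big(\E_\theta\|b\|_{H_1,\dots,H_{2k-1}}+q^{-m/2}\big).
\end{equation}

We next verify the hypothesis of Lemma \ref{concat}. A proper $K^p$-subspace $U$ of $K$ omits some $t^l$ with $0\leq l<p$, so it meets $t^lR_{\lfloor m/p\rfloor}\subset\A_m$ trivially. Thus a coset of $U$ contains at most a proportion $q^{-\lfloor m/p\rfloor}$ of any coset of $\A_m$. For $j\neq i$ we have
$$ a_ig_j=a_jg+(a_ib_j-a_jb_i)d, $$
so the event $a_j^{p-1}g_j\in U$ confines $d$ to a coset of a proper $K^p$-subspace. Its probability is at most $2m|a|q^{-\lfloor m/p\rfloor}\ll q^{-m/(2p)}$. For any $j$, and for fixed $d$ and $\xi$, the event $a_j^{p-1}\tilde g_j\in U$ confines $u$ in the same way, so it obeys the same bound.

Since $d^p\in K^p$, it follows that $p$ independent copies of the generator in \eqref{Hdef} are linearly independent over $K^p$ with probability $1-O(q^{-m/(2p)})$. These generators have degree $O(m)$. When they are independent, let $\Delta\in R$ be their determinant in the basis $1,t,\dots,t^{p-1}$. By Cramer's rule the sum of the $p$ copies of $H$ contains $\Delta\A_{N-O(m)}$, and so has index $q^{O(m)}$ in $\A_N$.

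Apply Lemma \ref{concat} to $b$, after dividing by its bound $n^{O(1)}$. With \eqref{bsmall}, this bounds \eqref{tele2} by
$$ n^{O(1)}\big(q^{-m/(2p)}+q^{O(m)-c_2n}\big)^{c} $$
for some $c=c(p,k)>0$. The claim follows when $\eta$ is small enough.
\end{proof}

\section{Proof of main theorem}\label{main-sec}

In this section we prove Theorem \ref{main} for $\mu$. We first describe $\mu$ on a line; this is a form of the observation from \cite{ccg,ss} mentioned in the introduction. For a prime $\pi$ and $X,Y,z\in\A$, put
$$ \psi_\pi(X,Y;z)\coloneqq\leg{(X+Yz^p)/\pi^\iota}{\pi}, $$
where $\iota=1$ if $\pi$ divides both $X$ and $Y$, and $\iota=0$ otherwise. This depends only on $z$ modulo $\pi$ and on $X,Y$ modulo $\pi^2$.

\begin{lemma}[The M\"obius function on a line]\label{pellet}
Suppose that $W(X,Y)\neq0$. There is $\eps\in\{0,\pm1\}$ such that, for all $z$ with $\deg(Yz^p)<\deg X$,
$$ \mu(X+Yz^p)=\eps\prod_{\pi^j\,\|\,W(X,Y)}\psi_\pi(X,Y;z)^j. $$
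\end{lemma}

\begin{proof}
Write $X=yX_1$ and $Y=yY_1$ with $y=\gcd(X,Y)$. We may assume that $y$ is squarefree, as otherwise we can take $\eps=0$. Put $P=X_1+Y_1z^p$. Its degree and leading coefficient do not depend on $z$, and so none of the signs below does.

We have $Y_1P'-Y_1'P=W(X_1,Y_1)$, and $\leg{Y_1}{P}=\pm\leg{X_1}{Y_1}=\pm1$ by reciprocity. By Pellet's formula and reciprocity,
$$ \mu(P)=\pm\leg{Y_1P'}{P}=\pm\leg{P}{W(X_1,Y_1)}. $$
Since $\mu(yP)=\mu(y)\mu(P)\leg Py^2$ and $W(X,Y)=y^2W(X_1,Y_1)$, we get $\mu(yP)=\pm\leg{P}{W(X,Y)}$. Finally $\leg P\pi=\pm\psi_\pi(X,Y;z)$, because $y$ is squarefree.
\end{proof}

We keep the random variables of Section \ref{line-sec}. For $z\in\A_{3m}$, the substitution $\xi\mapsto\xi+dz$ preserves their joint distribution and the weight $\rho$. It replaces $F$ by
$$ F_z\coloneqq F+wd^{p-1}z^p, $$
and $\deg(F_z-F)<n-pm$. Write $\Phi(F)\coloneqq\prod_i\mu(a_iF+b_i)$.

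\begin{proposition}[Cancellation on regular lines]\label{cancel}
There is $c=c(p,k,\eta)>0$ such that
$$ \E\Big(1_{W_1,\dots,W_k\textnormal{ regular}}\,\big|\E_{z\in\A_{3m}}\Phi(F_z)\big|\Big)\ll q^{-cn}. $$
\end{proposition}

\begin{proof}
Fix $d,\xi,f$, so that $w$ is uniform in a residue class modulo $d$ in $\M_N$. We may assume that $G\coloneqq dg_1\cdots g_k$ is non-zero, since otherwise some $W_i$ vanishes. Note that $\deg G=O(m)$. We have $a_iF_z+b_i=X_i+Y_iz^p$, where
$$ X_i=\frac{g_i+a_iw\xi^p}{d},\qquad Y_i=a_iwd^{p-1},\qquad W(X_i,Y_i)=Y_i^2(X_i/Y_i)'=d^{p-2}W_i. $$
We record two facts about the distribution of $W_i$.
\begin{itemize}
\item[(a)] Each value of $W_i$ has probability at most $q^{\lceil N/p\rceil-N+m}\leq q^{-3n/5}$.
\item[(b)] Let $\pi\nmid a_ig_i$, and suppose that $w$ is uniform modulo $\pi^2$. Then $\pi\mid W_i$ with probability $1/|\pi|$, and conditionally on this event $w$ is uniform modulo $\pi$.
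\end{itemize}
For (a), recall that the kernel of $w\mapsto W_i$ has rank one. For (b), note that $(w,w')$ is uniform in $(\A/\pi\A)^2$ and that $W_i=W(g_i,a_i)w-a_ig_iw'$.

Call $w$ \emph{good} if all the $W_i$ are regular and some prime $\pi_0\nmid G$ of degree $m$ divides $W_1$ to an odd power. If the $W_i$ are regular and $w$ is not good, then $W_1=xy_1y_2^2$ with $\deg x\leq\gamma n$ and $y_1\mid G$. There are at most $q^{(1/2+\gamma)n+O(m)}$ such polynomials. By (a), this case has probability at most $q^{-n/20}$. So we need only consider good $w$.

\emph{Step 1: separating the primes.} A \emph{label} consists of
\begin{itemize}
\item a squarefree monic $Q$ of degree at most $n/5$, divisible by every prime factor of $G$;
\item a prime $\pi_0\mid Q$ of degree $m$ with $\pi_0\nmid G$;
\item exponents $j_{\pi,i}\in\{0,1,2\}$, for $\pi\mid Q$ and $1\leq i\leq k$, with $j_{\pi_0,1}=1$.
\end{itemize}
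Say that $w$ is \emph{compatible} with the label if $\pi_0\mid W_1$ and $Q\mid GW_1\cdots W_k$. By the divisor bound, each $w$ with $W_1\cdots W_k\neq0$ is compatible with at most $q^{o(n)}$ labels. There are at most $q^{n/5+o(n)}$ labels in all. So (a) gives
\begin{equation}\label{mass}
\sum_{\text{labels}}\mathbf P(w\text{ is compatible})\leq q^{o(n)}.
\end{equation}

Given a label and $w$, define a function on $\A_{3m}$ by
$$ \psi(z)\coloneqq\prod_{\pi\mid Q}\prod_{i=1}^k\psi_\pi(X_i,Y_i;z)^{j_{\pi,i}}, $$
where a zeroth power is $1$. Both $\psi$ and compatibility depend only on the class of $w$ modulo $dQ^2$.

We also define subgroups $H_1,\dots,H_r$ of $\A_{3m}$, where $r\coloneqq\lceil2k/\eta\rceil$. If $W_1\cdots W_k\neq0$, it has at most $r$ prime factors $\pi$ of degree $m$ that do not divide $Q$. List the groups $\pi\A_{2m}$ for these primes in some fixed order, and fill the rest of the list with copies of $\A_{3m}$. If $W_1\cdots W_k=0$, let every $H_j$ be $\A_{3m}$.

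Suppose that $w$ is good. Let $Q$ be the product of $\pi_0$, the primes dividing $G$, and the primes of degree other than $m$ dividing $W_1\cdots W_k$, each taken once. By regularity, $\deg Q\leq k\gamma n+O(m)\leq n/5$. Let $j_{\pi,i}$ be $0$, $1$ or $2$ according as the multiplicity of $\pi$ in $d^{p-2}W_i$ is zero, odd, or even and positive. This is a compatible label. By Lemma \ref{pellet}, $\Phi(F_z)$ is $\psi(z)$ times a product of $1$-bounded functions, each invariant under one of the $H_j$. Thus \eqref{gvn} gives
$$ |\E_z\Phi(F_z)|\leq\|\psi\|_{H_1,\dots,H_r}. $$
In view of \eqref{mass}, it now suffices to prove, for each fixed label, that
\begin{equation}\label{labelgoal}
\E\big(\|\psi\|_{H_1,\dots,H_r}\bigm|w\text{ is compatible}\big)\ll q^{-c'm},\qquad c'=c'(r)>0.
\end{equation}

\emph{Step 2: removing the primes outside $Q$.} Condition on a compatible class of $w$ modulo $dQ^2$. This fixes $\psi$. Since $\deg(dQ^2)+2m\leq N$, the polynomial $w$ is still uniform modulo $\pi^2$ for each prime $\pi\nmid Q$ of degree $m$. By (b), any such prime divides $W_1\cdots W_k$ with probability at most $kq^{-m}$. For distinct primes $\pi_1,\pi_2$ of degree $m$, we have $\pi_1\A_{2m}+\pi_2\A_{2m}=\A_{3m}$. Hence two independent copies of $H_j$ have sum $\A_{3m}$ with probability at least $1-kq^{-m}$.

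By Lemma \ref{concat} with $\ell=2$ and $B=1$, the conditional expectation of $\|\psi\|_{H_1,\dots,H_r}$ is
$$ \ll\big(q^{-m}+\|\psi\|_{U^{s'}(\A_{3m})}\big)^{c''}, $$
where $s'$ and $c''>0$ depend only on $r$. By H\"older's inequality, \eqref{labelgoal} will follow from
\begin{equation}\label{weilgoal}
\E\big(\|\psi\|_{U^{s'}(\A_{3m})}^{2^{s'}}\bigm|w\text{ is compatible}\big)\ll q^{-m/2}.
\end{equation}

\emph{Step 3: cancellation at $\pi_0$.} Compatibility consists of the condition $\pi_0\mid W_1$ and a condition on $w$ modulo $d(Q/\pi_0)^2$. Fix the latter class. This fixes all the factors of $\psi$ at primes other than $\pi_0$. By (b), $w$ remains uniform modulo $\pi_0$. The case $\pi_0\mid w$ contributes at most $q^{-m}$.

Expand the norm in \eqref{weilgoal} as an average over cubes $(z_\omega)$ in $\A_{3m}$, and put $\xi_\omega\coloneqq\xi+dz_\omega$. When $\pi_0\nmid w$, the factors at $\pi_0$ multiply to $\leg{P(w)}{\pi_0}$, where
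$$ P(w)\coloneqq\prod_\omega\prod_{i=1}^k\big(g_i+a_i\xi_\omega^pw\big)^{j_{\pi_0,i}}. $$
Regard $P$ as a polynomial over $\A/\pi_0\A$. If $\pi_0\nmid\xi_0$, then the factor with $(i,\omega)=(1,0)$ has a root, and this factor occurs to the first power. Another factor shares that root only if
$$ a_1g_i\xi_0^p\equiv a_ig_1\xi_\omega^p\pmod{\pi_0}. $$
For $\omega=0$ and $i\neq1$ this is impossible, since $a_1g_i-a_ig_1=(a_1b_i-a_ib_1)d$, and $a_1b_i-a_ib_1$ is non-zero of degree less than $m$. For $\omega\neq0$ it has probability $q^{-m}$, since $\pi_0\nmid a_ig_1$ and $\xi_0,\xi_\omega$ are independent and uniform modulo $\pi_0$.

So $P$ has a simple root for all but a proportion $O(q^{-m})$ of the cubes. For those cubes, Weil's bound shows that the average over $w$ is $O(q^{-m/2})$. This proves \eqref{weilgoal}.
\end{proof}

We can now prove Theorem \ref{main} for $\mu$. If $|I|\leq q^{n-m}$, the trivial bound suffices. Otherwise $1_I(F_z)=1_I(F)$ for all $z\in\A_{3m}$. We use the uniformity of $F$, then Proposition \ref{cover} with Cauchy--Schwarz, and then the substitution $\xi\mapsto\xi+dz$. This gives
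\begin{align*}
q^{-n}\sum_{F\in I}\Phi(F)&=\E\,\rho\,1_I(F)\Phi(F)+O(q^{-cm})\\
&=\E\,\rho\,1_I(F)\,\E_{z\in\A_{3m}}\Phi(F_z)+O(q^{-cm}).
\end{align*}
The weight $\rho$ is bounded by $n^{O(1)}$ and vanishes unless all the $W_i$ are regular. By Proposition \ref{cancel}, the right side is $O(q^{-\delta n})$ if $\delta$ is small enough in terms of $p,k,\eta$. Since $\eta$ depends only on $p$ and $k$, the claim follows.

\section{Applications}\label{applications}

We first complete the proof of Theorem \ref{main}.

\begin{proof}[Proof of Theorem \ref{main} for $\lambda$]
Let $\delta_0<1$ be the exponent for $\mu$, and put $\delta\coloneqq\delta_0/(10k)$. We have $\lambda(X)=\sum_{r^2\mid X}\mu(X/r^2)$, where $r$ is monic and only one term is non-zero. The number of non-zero polynomials of degree at most $(1+\delta)n$ with a divisor $r^2$, $\deg r>2\delta n$, is $O(q^{(1-\delta)n})$. So in the expansion of each $\lambda(a_iF+b_i)$ we may keep only the terms with $\deg r_i\leq2\delta n$.

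There are $O(q^{2k\delta n})$ tuples $(r_i)$. For each one, the conditions $r_i^2\mid a_iF+b_i$ are inconsistent or define one class $F=MF_1+c$, with $M$ monic and $\deg c<\deg M\leq4k\delta n$. The variable $F_1$ runs over an interval in $\M_{n-\deg M}$, or over the empty set. The expressions $(a_iF+b_i)/r_i^2$ are pairwise non-proportional linear forms in $F_1$, with polynomial coefficients of degree at most $5k\delta n\leq\delta_0(n-\deg M)$. Each tuple thus contributes $O(q^{(1-\delta_0)n})$, and the total is $O(q^{(1-\delta)n})$.
\end{proof}

In the remaining proofs, $\delta<1$ denotes the least of the exponents in Theorem \ref{main} over the finitely many orders of correlation that occur.

\begin{proof}[Proof of Corollary \ref{parity}]
Fix signs $\eps_1,\dots,\eps_k$, and put
$$ A(F)\coloneqq\prod_{i=1}^k\big(1+\eps_i\lambda(F+h_i)\big)\geq0. $$
For squarefree monic $M$, let $\nu(M)$ be the number of roots of $\prod_i(F+h_i)$ modulo $M$. Expand the product and apply Theorem \ref{main} in each of these classes. For $\deg M\leq\delta n/2$, this gives
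$$ \sum_{\substack{F\in\M_n\\ M\mid\prod_i(F+h_i)}}A(F)=\frac{\nu(M)}{|M|}q^n+O\big(\nu(M)q^{(1-\delta)n}\big). $$
The errors sum to at most $q^{(1-\delta/2+o(1))n}$.

By admissibility, $\nu(\pi)\leq\min(k,|\pi|-1)$, so we have a sieve problem of dimension $k$. The fundamental lemma of the sieve \cite[Chapter 6]{fi} is combinatorial and applies equally to $\F_q[t]$. It shows that the sum of $A(F)$ over the $F$ in the statement is
$$ \big(1+O_{q,k}(e^{-\delta/(2\kappa)})+o(1)\big)\,q^n\prod_{\deg\pi\leq\kappa n}\Big(1-\frac{\nu(\pi)}{|\pi|}\Big). $$
The same holds with $1$ in place of $A(F)$. Since $2^{-k}A$ is the indicator of the chosen sign pattern, the first claim follows for small $\kappa$. The product is $\gg n^{-k}$, and each $F+h_i$ has at most $1/\kappa$ prime factors. Taking $\eps=2^{-k-1}$ gives the second claim.
\end{proof}

\begin{proof}[Proof of Corollary \ref{semiprime}]
Let $S_\ell$ be the part of the sum in which the smaller prime factor $\pi$ of $F$ has degree $\ell$. It has $\asymp q^n/(\ell n)$ terms, so $|\mathcal S_n|\asymp q^n(\log n)/n$. The ranges $\ell<2\log_qn$ and $\ell>\delta n/2$ contribute $O(q^n(\log\log n)/n)$ by the trivial bound. For the other $\ell$, Cauchy--Schwarz in the larger prime gives
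$$ |S_\ell|^2\leq q^{n-\ell}\sum_{\deg\pi_1=\deg\pi_2=\ell}\ \sum_{X\in\M_{n-\ell}}\prod_{i=1}^k\mu(\pi_1X+h_i)\mu(\pi_2X+h_i). $$
Two of these $2k$ forms are proportional only if $\pi_1h_j=\pi_2h_i$ for some $i,j$. As the $h_i$ are non-zero, this happens for at most $k^2$ values of $\pi_2$ for each $\pi_1$. Theorem \ref{main} applies to all the other pairs. Hence $S_\ell\ll q^n(q^{-\ell/2}+q^{-\delta n/4})$, and these bounds sum to $O(q^n/n)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{gauss}]
Fix $j$, and expand the $j$-th moment as a sum over $(h_1,\dots,h_j)\in\A_\ell^j$. If every shift occurs an even number of times, then $\E_F\prod_i\lambda(F+h_i)=1$. Otherwise this average is $O_j(q^{-\delta n})$ by Theorem \ref{main}. So the $j$-th moment differs by $O_j(q^{j\ell/2-\delta n})=o(1)$ from that of a normalised sum of $q^\ell$ independent random signs. The latter converges to the $j$-th Gaussian moment, and the claim follows by the method of moments.
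\end{proof}

\end{document}
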